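\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Real periodic Reeb flows and Berger's conjecture]{Real periodic Reeb flows, $A_k$-type Brieskorn manifolds and Berger's conjecture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if all geodesics of a Riemannian or reversible Finsler metric on $S^3$ are closed, then they all have the same prime length. This settles Berger's conjecture for the last remaining sphere, and hence in all odd dimensions. The main ingredient is a classification of the periodic Reeb flows on $S^2\times S^3$ which admit a free real structure and have the same index series as the round geodesic flow. They are exactly the standard flows on the $A_k$-type Brieskorn manifolds with $k$ odd. Symplectic homology then singles out $k=1$.
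\end{abstract}

\maketitle

\section{Introduction}

A contact form $\alpha$ on a closed connected manifold is called \emph{Besse} if all of its Reeb orbits are closed, and \emph{Zoll} if moreover they all have the same minimal period. A \emph{real structure} is an involution $\iota$ with $\iota^*\alpha=-\alpha$, and we call it \emph{free} if it has no fixed points.

Brieskorn manifolds are a rich source of real Besse contact forms, and the periodicity of their Reeb flows makes their Floer theory computable, see \cite{KvK16, Ue16, vK08}. Bae and Kwon \cite{BK21} turned the periodic flow on the $A_k$-type Brieskorn manifold into a Seidel operator and used it to determine the wrapped Floer homology rings of real Lagrangians. In this paper we go in the opposite direction, and ask to what extent Floer homology determines a real periodic Reeb flow.

The classical instance of this question concerns geodesics. A metric is called Besse or Zoll if the contact form on its unit cotangent bundle is. For a Riemannian or reversible Finsler metric, $(q,p)\mapsto(q,-p)$ is a free real structure. \emph{Berger's conjecture} asserts that every Besse Riemannian metric on a simply connected manifold is Zoll. It was proved for $S^2$ by Gromoll and Grove \cite{GG81}, and for topological spheres of dimension at least four by Radeschi and Wilking \cite{RW17}. Olsen \cite{Ol10} obtained partial results for $S^3$, but to our knowledge this case has remained open. We settle it here.

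\begin{theorem}\label{thm: berger}
If all geodesics of a Riemannian or reversible Finsler metric on $S^3$ are closed, then they all have the same prime length.
\end{theorem}

A simply connected Besse manifold has the integral cohomology ring of a compact rank one symmetric space, see \cite{FLS15}. In odd dimensions it is therefore a topological sphere. Together with \cite{GG81, RW17} and the Poincar\'e conjecture, Theorem \ref{thm: berger} gives the following.

\begin{corollary}
Berger's conjecture holds for all spheres, and for all manifolds of odd dimension.
\end{corollary}

We do not treat manifolds with the cohomology of a complex, quaternionic or octonionic projective space other than a sphere.

Theorem \ref{thm: berger} is a special case of a statement in contact geometry. It requires no convexity, and the real structure need not be the fiberwise antipodal map. A related result for $S^*S^2$ is due to Frauenfelder, Lange and Suhr \cite{FLaS19}.

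\begin{theorem}\label{thm: contact}
Let $\alpha$ be a Besse contact form for the standard contact structure on $S^*S^3$ which admits a free real structure. Then $\alpha$ is Zoll. In fact, up to scaling, it is strictly contactomorphic to the contact form of the round metric.
\end{theorem}

Here a \emph{strict} contactomorphism is a diffeomorphism which preserves the contact forms. The real structure cannot be dropped, because of Katok's non-reversible Finsler metrics, see Remark \ref{rem: katok}.

The difficulty in dimension three is that the round geodesic flow has very good imitations. For $m\geq1$ let
\begin{equation}\label{eq: brieskorn}
\Sigma_m=\{z\in\C^4 \;|\; z_0^{2m}+z_1^2+z_2^2+z_3^2=0,\ |z|=1\}
\end{equation}
be the $A_{2m-1}$-type Brieskorn manifold. It is diffeomorphic to $S^2\times S^3$, and $\Sigma_1=S^*S^3$. It carries a Besse contact form $\alpha_m$ with a free real structure, which is Zoll only for $m=1$, see Example \ref{ex: brieskorn}. On the other hand, van Koert \cite{vK08} observed that all $\Sigma_m$ have the same cylindrical contact homology. We show that there are no further imitations. In the statement, $P_\alpha$ is the \emph{index series} defined in \eqref{eq: series}. It counts the families of closed orbits by their indices, and for $\Sigma_1$ it equals
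$$
P_0(s):=\frac{s(1+s)}{1-s}=s+2s^2+2s^3+\cdots.
$$

\begin{theorem}\label{thm: classification}
Let $\alpha$ be a Besse contact form on $S^2\times S^3$ with $c_1(\ker\alpha)=0$ and $P_\alpha=P_0$, which admits a free real structure. Then, up to scaling, $\alpha$ is strictly contactomorphic to $\alpha_m$ for a unique $m\geq1$.
\end{theorem}

As a further application we obtain a rigidity result. For $\R P^n$ with $n\neq3$ the corresponding statement is due to Pries \cite{Pr09} and to Lin and Schmidt \cite{LS17}.

\begin{corollary}\label{cor: even}
Let $M$ be a closed three-manifold whose fundamental group is finite of even order, for example $\R P^3$. Then every Besse Riemannian metric on $M$ has constant curvature.
\end{corollary}

\subsection*{Outline of the proof}
The real structure permutes the families of closed orbits. Reducing the identity $P_\alpha=P_0$ modulo two shows that it must preserve each of them. It follows that the exceptional orbits form disjoint circle bundles over spheres, with \emph{even} Euler numbers. The orbit space is then a symplectic four-manifold containing disjoint symplectic spheres.

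Evenness forces these spheres to have positive self-intersection, so there is at most one. Positivity of the volume forces its self-intersection to be two. A theorem of McDuff identifies the orbit space with that of $\Sigma_m$, and this gives Theorem \ref{thm: classification}. Theorem \ref{thm: contact} follows because Uebele \cite{Ue16} distinguished the contact manifolds $\Sigma_m$ by symplectic homology with $\Z_2$-coefficients.

The parity of the indices, the resulting equivariant perfectness, and the use of Smith theory and of the reversal of geodesics go back to \cite{Wi01, Ol10, RW17}. For Riemannian metrics we claim no novelty for Lemmas \ref{lem: quotients} and \ref{lem: orientable}, nor for the description of the exceptional orbits in Proposition \ref{prop: exceptional}. The new steps are Proposition \ref{prop: onesphere} and the two ways of concluding from it.

\subsection{Organization of the paper}
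Section \ref{sec: periodic} introduces the index series and relates it to equivariant symplectic homology. In Section \ref{sec: real} we determine the exceptional orbits and the numerical invariants of the orbit space. Section \ref{sec: class} contains the proofs of Theorems \ref{thm: berger}, \ref{thm: contact} and \ref{thm: classification}. In Section \ref{sec: geodesic} we give a second proof of Theorem \ref{thm: berger} for Riemannian metrics, which uses no holomorphic curves, and we prove Corollary \ref{cor: even}.

\section{Periodic Reeb flows on $S^2\times S^3$}\label{sec: periodic}

\subsection{Morse--Bott components}
Let $Y$ be diffeomorphic to $S^2\times S^3$, and let $\alpha$ be a Besse contact form on $Y$ such that $\xi=\ker\alpha$ has $c_1(\xi)=0$. By Wadsley's theorem \cite{Wa75} the Reeb flow $\phi^t$ is periodic. We scale $\alpha$ so that its least period is $1$. Then $S^1=\R/\Z$ acts effectively on $Y$ with finite stabilizers, and $\alpha$ is Zoll if and only if the action is free. Orbits with non-trivial stabilizer are called \emph{exceptional}.

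The orbit space $B=Y/S^1$ is a closed orbifold on which $d\alpha$ induces a symplectic form. We orient $B$ by this form and denote its class by $E\in H^2(B;\Q)$. In particular $E^2>0$.

A \emph{Morse--Bott component} is a pair $(F,\ell)$, where $\ell>0$ and $F$ is a connected component of $\Fix(\phi^\ell)$. Since $\phi^\ell$ then has finite order, $F$ is a closed submanifold whose tangent spaces are the fixed spaces of $d\phi^\ell$. The fixed space of a symplectic linear map of finite order is symplectic, so $F$ is a contact submanifold. Its dimension is $1$, $3$ or $5$, and $F=Y$ if and only if $\ell\in\Z$. There are finitely many components with $\ell\leq1$.

\begin{lemma}\label{lem: quotients}
If $\dim F=3$, then $F/S^1$ is homeomorphic to $S^2$. In all cases $F/S^1$ has no odd rational homology, and the polynomial $p_F(s):=\sum_j \dim H_{2j}(F/S^1;\Q)s^j$ equals $1$, $1+s$ or $(1+s)^2$ according as $\dim F$ is $1$, $3$ or $5$.
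\end{lemma}

\begin{proof}
The case $\dim F=1$ is clear. For $F=Y$, the rational Gysin sequence gives $H^1(B;\Q)=0$ and an exact sequence
\begin{equation}\label{eq: gysinB}
0\longrightarrow \Q\cdot E\longrightarrow H^2(B;\Q)\longrightarrow H^2(Y;\Q)\longrightarrow0 .
\end{equation}
The claim follows by Poincar\'e duality.

Let $\dim F=3$. Choose a subgroup $\Z_p$ of prime order in the group generated by $\phi^\ell$. The component of $\Fix(\Z_p)$ containing $F$ is a proper contact submanifold, so it equals $F$. By the Smith inequality,
$$
2+2\dim H_1(F;\Z_p)=\dim H_*(F;\Z_p)\leq\dim H_*(Y;\Z_p)=4 .
$$
The quotient $F/S^1$ is a closed oriented surface, and $H_1(F;\Z_p)$ surjects onto its first homology. Hence its genus is zero.
\end{proof}

\subsection{Indices}
Choose an $S^1$-invariant compatible complex structure $J$ on $\xi$, so that the linearized flow is unitary.

\begin{lemma}\label{lem: maslov}
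There are an integer $I$ and a unit section $\Omega$ of $\det_\C\xi$ such that
$$
d\phi^t\,\Omega(y)=e^{2\pi iIt}\,\Omega(\phi^t y).
$$
Consequently the first Chern class of the orbifold $B$ is $I\cdot E$.
\end{lemma}

\begin{proof}
Take any unit section $\Omega_0$ and write $d\phi^t\Omega_0(y)=e^{2\pi ig(t,y)}\Omega_0(\phi^ty)$ with $g(0,\cdot)=0$. Then $g(t+t',y)=g(t',y)+g(t,\phi^{t'}y)$, and $I:=g(1,y)$ is a constant integer. The function $k(y)=\int_0^1g(t,y)\,dt$ satisfies $k(\phi^ty)=k(y)+It-g(t,y)$. Hence $\Omega=e^{-2\pi ik}\Omega_0$ has the required property. It identifies $\det TB$ with the line bundle associated to $Y\to B$ with weight $I$, whose first Chern class is $I\cdot E$.
\end{proof}

Let $(F,\ell)$ be a Morse--Bott component. The eigenvalues of $d\phi^\ell$ on $\xi$ are constant along $F$. By Lemma \ref{lem: maslov} they can be written as $e^{2\pi i\theta_1}$ and $e^{2\pi i\theta_2}$ with $\theta_1+\theta_2=I\ell$. We put
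\begin{equation}\label{eq: index}
\mu(F,\ell):=2\lceil\theta_1\rceil+2\lceil\theta_2\rceil-2 .
\end{equation}
This even integer does not depend on the choice of $\theta_1,\theta_2$, and
\begin{equation}\label{eq: shift}
\mu(F,\ell+1)=\mu(F,\ell)+2I .
\end{equation}

In a trivialization of $\xi$ along an orbit in $F$ which is compatible with $\Omega$, the linearized flow is homotopic with fixed end points to the sum of the rotations by $2\pi\theta_1$ and $2\pi\theta_2$. Therefore
$$
\mu(F,\ell)=\mu_{\mathrm{RS}}(F,\ell)-\tfrac12\dim(F/S^1),
$$
where $\mu_{\mathrm{RS}}$ is the Robbin--Salamon index. Since $H^1(Y;\Z)=0$, all trivializations of $\det_\C\xi$ are homotopic and give the same index.

\subsection{The index series}
We define the \emph{index series} of $\alpha$ as the formal sum over all Morse--Bott components
\begin{equation}\label{eq: series}
P_\alpha(s):=\sum_{(F,\ell)}s^{\mu(F,\ell)/2}\,p_F(s).
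\end{equation}
A priori it may have infinite coefficients or infinitely many negative powers. By \eqref{eq: shift}, neither happens if and only if $I>0$. In that case
\begin{equation}\label{eq: periodicseries}
P_\alpha(s)=\frac{1}{1-s^I}\sum_{(F,\ell),\ \ell\leq1}s^{\mu(F,\ell)/2}\,p_F(s).
\end{equation}

\begin{example}\label{ex: brieskorn}
On the manifold $\Sigma_m$ of \eqref{eq: brieskorn}, with $z_j=x_j+iy_j$, let
$$
\alpha_m=\frac{\sum_{j=0}^3(x_jdy_j-y_jdx_j)}{2\pi\left(|z_0|^2+m|z_1|^2+m|z_2|^2+m|z_3|^2\right)} .
$$
This form defines the standard contact structure of the link, and its Reeb flow is
$$
\phi^t(z)=(e^{2\pi it}z_0,\,e^{2\pi imt}z_1,\,e^{2\pi imt}z_2,\,e^{2\pi imt}z_3).
$$
For $m=1$ it is the geodesic flow of a round three-sphere. Complex conjugation is a real structure, and it is free because the defining polynomial has no non-zero real roots.

For $m\geq2$ the exceptional orbits form the submanifold $\{z_0=0\}\cong\R P^3$, with stabilizer $\Z_m$. The residue volume form has weight $1+3m-2m$, so $I=m+1$. (The number $2I$ is the degree $k+3$ of the Seidel operator in \cite{BK21} for $n=3$ and $k=2m-1$.) The periods are the numbers $j/m$ with $j\geq1$, and for the component of period $j/m$ we can take $\theta_1=j$ and $\theta_2=j/m$. Hence
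$$
P_{\alpha_m}(s)=\frac{(s+\dots+s^{m-1})(1+s)+s^m(1+s)^2}{1-s^{m+1}}=P_0(s).
$$
\end{example}

We use the following Morse--Bott spectral sequence.

\begin{theorem}[{Kwon--van Koert \cite[Theorem 5.4]{KvK16}}]\label{thm: kvk}
Let $W$ be a Liouville domain whose tangent bundle is symplectically trivial. Suppose that the Reeb flow on $\partial W$ is periodic and preserves a compatible complex structure on the contact distribution. Then there is a spectral sequence converging to the positive equivariant symplectic homology $\SH^{+,S^1}_*(W;\Q)$, whose first page is the direct sum, over all Morse--Bott components, of the groups $H^{S^1}_*(F;\Q)$ shifted up by $\mu_{\mathrm{RS}}(F,\ell)-\frac12\dim(F/S^1)$.
\end{theorem}

\begin{proposition}\label{prop: series}
Every Besse contact form $\alpha$ for the standard contact structure on $S^*S^3$ satisfies $P_\alpha=P_0$.
\end{proposition}

\begin{proof}
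The form $\alpha$ is induced on the boundary of a fiberwise starshaped domain $W\subset T^*S^3$, to which Theorem \ref{thm: kvk} applies. We have $H_*^{S^1}(F;\Q)=H_*(F/S^1;\Q)$. By Lemma \ref{lem: quotients} and \eqref{eq: index}, the first page is concentrated in even total degrees. So the spectral sequence degenerates and
$$
P_\alpha(s)=\sum_j\dim \SH^{+,S^1}_{2j}(W;\Q)\,s^j .
$$
The right-hand side is invariant under Liouville homotopies, so it is the same for all starshaped domains. For the round one it equals $P_0$ by Example \ref{ex: brieskorn}.
\end{proof}

\section{Real structures and the space of orbits}\label{sec: real}

In this section we assume in addition that $P_\alpha=P_0$ and that $\iota$ is a free real structure. Since $\iota\phi^t=\phi^{-t}\iota$, the flow and the involution generate an action of $O(2)$.

\subsection{Exceptional orbits}

\begin{lemma}\label{lem: free}\
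\begin{enumerate}
\item No Reeb orbit is mapped to itself by $\iota$.
\item Let $C\subset Y$ be a closed connected $O(2)$-invariant contact submanifold of dimension three, on which all $S^1$-stabilizers are equal. Then the circle bundle $C\to C/S^1$ has even Euler number.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\iota y=\phi^ty$, then $\iota$ fixes $\phi^{t/2}y$. This proves (1).

For (2), let $\Z_m$ be the common stabilizer. By (1), the group $O(2)/\Z_m\cong O(2)$ acts freely on $C$, and so it defines a plane bundle over the closed surface $C/O(2)$. The pullback of this bundle to the double cover $C/S^1$ is the plane bundle associated to $C\to C/S^1$. A double cover of closed surfaces induces the zero map on $H^2(\,\cdot\,;\Z_2)$. Hence the second Stiefel--Whitney class of the pullback vanishes.
\end{proof}

\begin{proposition}\label{prop: exceptional}
The union of the exceptional orbits consists of finitely many disjoint $\iota$-invariant three-manifolds $C_1,\dots,C_r$, where $r\geq0$. All points of $C_i$ have the same stabilizer $\Z_{m_i}$, and $C_i$ is a circle bundle over a sphere $S_i\subset B$. Its Euler number $e_i=m_i\,E\cdot S_i$ is even and positive. Moreover
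\begin{equation}\label{eq: meanindex}
I=2+\sum_{i=1}^r(m_i-1).
\end{equation}
\end{proposition}

\begin{proof}
The involution permutes the components of each $\Fix(\phi^\ell)$. We first note that it preserves their indices. Using an $O(2)$-invariant metric, we can choose $J$ so that $d\iota$ is antilinear. Then $d\phi^\ell(\iota y)$ is conjugate to $d\phi^\ell(y)^{-1}$ by an antilinear map, so it has the same eigenvalues as $d\phi^\ell(y)$. Thus \eqref{eq: index} gives $\mu(\iota F,\ell)=\mu(F,\ell)$.

By Lemma \ref{lem: free}, an invariant component has dimension $3$ or $5$. By Lemma \ref{lem: quotients}, its polynomial $p_F$ is then $(1+s)$ times a polynomial with non-negative integer coefficients. Collecting the invariant components and the pairs of exchanged components separately, we get
$$
s+2s^2+2s^3+\cdots=(1+s)A(s)+2R(s),
$$
where $A$ and $R$ are power series with non-negative integer coefficients. Modulo two this reads $(1+s)A\equiv s$, that is, $A\equiv s+s^2+s^3+\cdots$. Hence the coefficient of $s^j$ in $A$ is at least one for every $j\geq1$. Then $(1+s)A$ already dominates the left-hand side coefficientwise, and so $R=0$. We conclude that every Morse--Bott component is $\iota$-invariant. In particular there is none of dimension one.

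Every exceptional orbit therefore lies in a three-dimensional component $C$. Let $y\in C$ be a point whose stabilizer $G$ has maximal order among the points of $C$. The component of $\Fix(G)$ through $y$ is contained in $C$ and is not one-dimensional, so it equals $C$. Thus all points of $C$ have stabilizer $G$, and $C$ is a component of $\Fix(G)$. It follows that two such submanifolds are equal or disjoint. We call them $C_1,\dots,C_r$.

The quotient $S_i=C_i/S^1$ is a sphere by Lemma \ref{lem: quotients}. The form $m_i\alpha$ is a connection form on $C_i\to S_i$, so the Euler number is $m_i\,E\cdot S_i>0$. It is even by Lemma \ref{lem: free}.

Finally, the components with $\ell\leq1$ are $(Y,1)$ and the $(C_i,j/m_i)$ with $1\leq j<m_i$. Multiplying \eqref{eq: periodicseries} by $1-s$ and letting $s\to1$ gives $2=\big(4+2\sum_i(m_i-1)\big)/I$. This is \eqref{eq: meanindex}.
\end{proof}

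\subsection{Smoothing the orbit space}\label{sec: smoothing}
By Proposition \ref{prop: exceptional}, the orbifold $B$ is singular exactly along the spheres $S_i$. We recall the standard way to remove singularities of this kind.

By the symplectic neighborhood theorem, a neighborhood of $S_i$ carries a Hamiltonian circle action which rotates the normal directions. It is covered by equivariant Darboux charts modelled on $\C\times(\C/\Z_{m_i})$, with coordinates $(z,w)$, in which the circle acts on the second factor. The transition maps commute with the action and preserve $|w|$. Now compose each chart with the homeomorphism
\begin{equation}\label{eq: root}
\C/\Z_{m_i}\longrightarrow\C,\qquad \rho e^{i\varphi}\longmapsto m_i^{-1/2}\rho\, e^{im_i\varphi},
\end{equation}
which preserves the area form. The transition maps remain smooth. In this way the underlying space of $B$ becomes a smooth symplectic four-manifold $(X,\omega)$ with $[\omega]=E$, in which the $S_i$ are disjoint symplectic spheres. It is simply connected because $Y$ is.

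We identify homology classes in $X$ with their Poincar\'e duals. The linearization of \eqref{eq: root} has winding number $m_i-1$ along a loop which covers the meridian of $S_i$ exactly $m_i$ times. Hence Lemma \ref{lem: maslov} gives
\begin{equation}\label{eq: chern}
c_1(X)=I\cdot E+\sum_{i=1}^r\Big(1-\frac1{m_i}\Big)S_i .
\end{equation}
By Lemma \ref{lem: quotients} we have $b_2(X)=2$. Since $X$ is almost complex and simply connected, $b_2^+(X)$ is odd. Therefore
\begin{equation}\label{eq: signature}
b_2^+(X)=b_2^-(X)=1,\qquad c_1(X)^2=2\chi(X)+3\sigma(X)=8 .
\end{equation}

\subsection{The exceptional sphere}
The next proposition is the central step. It shows that a flow which is not Zoll has exactly the invariants of one of the Brieskorn manifolds in Example \ref{ex: brieskorn}.

\begin{proposition}\label{prop: onesphere}
Suppose that $\alpha$ is not Zoll. Then $r=1$. Writing $C=C_1$, $S=S_1$ and $m=m_1$, we have
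$$
I=m+1,\qquad C\cong\R P^3,\qquad S\cdot S=2,\qquad E=\tfrac1m S .
$$
\end{proposition}

\begin{proof}
Put $n_i=S_i\cdot S_i$. The adjunction formula says that $c_1(X)\cdot S_i=2+n_i$. Pairing \eqref{eq: chern} with $S_i$ gives $2+n_i=Ie_i/m_i+(1-1/m_i)n_i$, that is,
\begin{equation}\label{eq: selfint}
n_i=Ie_i-2m_i .
\end{equation}
By Proposition \ref{prop: exceptional} we have $e_i\geq2$ and $I\geq m_i+1$. Hence $n_i\geq2$ for every $i$. The classes $S_i$ are pairwise orthogonal and $b_2^+(X)=1$, so $r=1$. Then \eqref{eq: meanindex} gives $I=m+1$.

Write $n=n_1$ and $e=e_1$. From \eqref{eq: chern}, \eqref{eq: signature} and the adjunction formula we obtain
$$
I^2E^2=\Big(c_1(X)-\Big(1-\frac1m\Big)S\Big)^2=8-4\Big(1-\frac1m\Big)-n\Big(1-\frac1{m^2}\Big).
$$
The left-hand side is positive and $m\geq2$. Thus $0<6-\frac34n$, that is, $n<8$. If $e\geq4$, then \eqref{eq: selfint} gives $n\geq4(m+1)-2m\geq8$, a contradiction. Since $e$ is even and positive, we conclude that $e=2$. Hence $C\cong\R P^3$, and $n=2$ by \eqref{eq: selfint}.

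Now $c_1(X)\cdot S=4$, so the class $c_1(X)-2S$ is orthogonal to $S$ and has square zero. The orthogonal complement of $S$ is negative definite, and therefore $c_1(X)=2S$. Substituting this into \eqref{eq: chern} gives $E=S/m$.
\end{proof}

\begin{remark}\label{rem: katok}
Let $V$ be the unit Hopf vector field on the round $S^3$. The Hamiltonian $|p|+\frac{m-1}{m+1}\,p(V)$ on $T^*S^3$ defines a non-reversible Besse Finsler metric, one of Katok's examples \cite{Zi83}. For $m\geq2$ its exceptional orbits form a three-sphere with stabilizer $\Z_m$. This is the solution $e=1$, $n=1-m$ of \eqref{eq: selfint}, which the free real structure rules out.
\end{remark}

\section{Classification}\label{sec: class}

\subsection{Identifying the orbit space}
We use two results on symplectic four-manifolds. In the first one, a pair $(X,S)$ is called \emph{minimal} if $X\setminus S$ contains no symplectic sphere of self-intersection $-1$.

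\begin{theorem}[{McDuff \cite[Theorem 1.4 and Corollary 1.5]{Mc90}}]\label{thm: mcduff}
Let $S$ be a symplectic sphere with $S\cdot S=2$ in a closed connected symplectic four-manifold $(X,\omega)$, and suppose that $(X,S)$ is minimal. Then $(X,S)$ is diffeomorphic to $S^2\times S^2$ with its diagonal, and the triple $(X,S,\omega)$ is determined up to symplectomorphism by the class $[\omega]$.
\end{theorem}

\begin{theorem}[{Ohta--Ono \cite{OO96}, Lalonde--McDuff \cite{LM96}}]\label{thm: monotone}
A closed connected symplectic four-manifold with $c_1=\lambda[\omega]$ for some $\lambda>0$ is diffeomorphic to a del Pezzo surface. Cohomologous symplectic forms on $S^2\times S^2$ are symplectomorphic.
\end{theorem}

Let $(Y,\alpha)$ be as in Section \ref{sec: real}. We put $m=1$ if $\alpha$ is Zoll, and otherwise we take $m$ from Proposition \ref{prop: onesphere}. By Example \ref{ex: brieskorn}, all results of Section \ref{sec: real} also apply to $(\Sigma_m,\alpha_m)$. We denote the objects associated to $(\Sigma_m,\alpha_m)$ by $B'$, $X'$, $S'$ and $E'$.

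\begin{lemma}\label{lem: orbifolds}
The symplectic orbifolds $B$ and $B'$ are isomorphic.
\end{lemma}

\begin{proof}
Suppose first that $m=1$. Then $B=X$ is a manifold, and $E$ is an integral class. By \eqref{eq: meanindex} and \eqref{eq: chern} we have $c_1(B)=2E$. The only del Pezzo surface whose first Chern class is divisible by two is $S^2\times S^2$. Theorem \ref{thm: monotone} therefore shows that $B$ is $S^2\times S^2$ with the product form in the class $c_1/2$. The same holds for $B'$.

Now let $m\geq2$. The lattice $H_2(X;\Z)$ is unimodular of rank two and indefinite, and $S\cdot S=2$. So the orthogonal complement of $S$ is generated by a class of square $-2$, and the pair $(X,S)$ is minimal. The same holds for $(X',S')$. Since $E=S/m$ and $E'=S'/m$, Theorem \ref{thm: mcduff} provides a symplectomorphism $f:(X,S)\to(X',S')$.

By the uniqueness of symplectic tubular neighborhoods up to isotopy, we may assume that near $S$ the map $f$ intertwines the circle actions of Section \ref{sec: smoothing}. No flux obstructs cutting off the isotopy, since the neighborhoods are simply connected. In the smooth charts of $X$ and $X'$ we then have
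$$
f(z,w)=\big(a(z,|w|^2),\,e^{ib(z,|w|^2)}w\big)
$$
with smooth $a$ and $b$. Under \eqref{eq: root} this map lifts to
$$
(z,w)\longmapsto\big(a(z,|w|^2/m),\,e^{ib(z,|w|^2/m)/m}w\big),
$$
which is smooth and $\Z_m$-equivariant. Thus $f$ is an isomorphism of symplectic orbifolds $B\to B'$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm: classification}]
Let $f:B\to B'$ be the isomorphism of Lemma \ref{lem: orbifolds}. Principal circle orbibundles over $B$ are classified by their Euler classes in $H^2_{\mathrm{orb}}(B;\Z)=H^2_{S^1}(Y;\Z)$, see \cite[Chapter 4]{BG08}. This group is torsion-free, because the Borel construction of $Y$ is simply connected. As $f^*E'=E$, the map $f$ lifts to an $S^1$-equivariant diffeomorphism $\tilde f:Y\to\Sigma_m$.

The form $\tilde f^*\alpha_m-\alpha$ is closed and vanishes on the Reeb vector field. So it equals $dg$ for an $S^1$-invariant function $g$. The composition of $y\mapsto\phi^{-g(y)}y$ with $\tilde f$ is then a strict contactomorphism. The integer $m$ is unique, since it is the largest order of a stabilizer.
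\end{proof}

\begin{theorem}[{Uebele \cite{Ue16}}]\label{thm: uebele}
The Brieskorn manifolds $\Sigma_m$, $m\geq1$, are pairwise non-contactomorphic.
\end{theorem}

Uebele's proof uses positive symplectic homology with $\Z_2$-coefficients. A second proof, based on the Gerstenhaber bracket, was given by Evans and Lekili \cite{EL23}.

\begin{proof}[Proof of Theorem \ref{thm: contact}]
The manifold $S^*S^3$ is diffeomorphic to $S^2\times S^3$, and its contact structure has vanishing first Chern class. By Proposition \ref{prop: series} and Theorem \ref{thm: classification}, a multiple of $\alpha$ is strictly contactomorphic to some $\alpha_m$. In particular $\Sigma_m$ is contactomorphic to $S^*S^3=\Sigma_1$. Theorem \ref{thm: uebele} gives $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: berger}]
The geodesic flow is the Reeb flow of the canonical one-form on the unit cotangent bundle of the metric, and periods of Reeb orbits are lengths of closed geodesics. If the metric is reversible, then $(q,p)\mapsto(q,-p)$ is a free real structure. Now apply Theorem \ref{thm: contact}.
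\end{proof}

\section{Geodesic flows}\label{sec: geodesic}

In this section $M=S^3$ carries a Besse Riemannian metric, $Y$ is its unit tangent bundle, $\pi:Y\to M$ is the projection, and $\iota(v)=-v$. We prove once more that the metric is Zoll. The argument relies on Section \ref{sec: real}, but not on Theorems \ref{thm: kvk}, \ref{thm: mcduff}, \ref{thm: monotone} or \ref{thm: uebele}.

\subsection{The energy functional}
Let $\Lambda$ be the Hilbert manifold of free loops in $M$, with its $S^1$-action by rotation, and identify $M$ with the set of constant loops. The non-constant critical manifolds of the energy are the Morse--Bott components $(F,\ell)$, on which $t\in S^1$ acts by $\phi^{\ell t}$.

These critical manifolds are non-degenerate, since the periodic normal Jacobi fields form the fixed space of $d\phi^\ell$ on $\xi$. The Morse index of $(F,\ell)$ is $\mu_{\mathrm{RS}}(F,\ell)-\frac12\dim(F/S^1)=\mu(F,\ell)$, by the comparison of the Morse and Maslov indices \cite{Du76, LL02}. Passing a critical level attaches the negative disk bundles $S^1$-equivariantly \cite{Kl78}.

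\begin{lemma}\label{lem: orientable}
All negative bundles are orientable, and $P_\alpha=P_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: quotients} and $\pi_1(Y)=0$, the group $H_1(F;\Z)$ is generated by simple Reeb orbits in $F$. Consider one of them. Its points are $j$-fold iterates $c^j$ of a prime geodesic $c$, and the monodromy of the negative bundle along it is the action of a generator of $\Z_j$ on the negative space of $c^j$. The fixed subspace is the negative space of $c$. It has even codimension because all indices are even. So the eigenvalue $-1$ has even multiplicity, and the monodromy preserves the orientation.

By the Thom isomorphism and Lemma \ref{lem: quotients}, each critical manifold contributes to the rational equivariant homology in even degrees only. Hence
$$
P_\alpha(s)=\sum_j\dim H^{S^1}_{2j}(\Lambda,M;\Q)\,s^j .
$$
This does not depend on the metric, and it equals $P_0$ for the round one.
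\end{proof}

\subsection{A second proof of Theorem \ref{thm: berger} for Riemannian metrics}
Suppose that the metric is not Zoll. By Lemma \ref{lem: orientable}, Proposition \ref{prop: onesphere} applies. The lengths of the closed geodesics are then the numbers $j/m$ with $j\geq1$. The critical manifold of length $j/m$ is $Y$ if $m$ divides $j$, and is $C\cong\R P^3$ otherwise.

Along $C$, one eigenvalue of $d\phi^{1/m}$ on $\xi$ equals $1$, and $I=m+1$. So for the length $j/m$ we can take $\theta_1=j$ and $\theta_2=j/m$, and the index is
$$
2j+2\lceil j/m\rceil-2 .
$$
This equals $2$ for $j=1$, equals $4$ for $j=2$, and is at least $6$ for $j\geq3$. Let $\Lambda_j$ be a sublevel set of the energy just above the $j$-th of these critical levels. Homology has integer coefficients unless indicated otherwise. We obtain a contradiction from the following two lemmas.

\begin{lemma}\label{lem: onto}
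The map $H_5(\Lambda_1,M)\to H_5(\Lambda,M)$ is surjective.
\end{lemma}

\begin{proof}
For every $S^1$-pair the Gysin sequence contains an exact segment
$$
H_4^{S^1}\xrightarrow{\ \delta\ }H_5\longrightarrow H_5^{S^1},
$$
which is natural in the pair. For the round metric, the first critical manifold has index $2$ and a free action with quotient $S^2\times S^2$, while all others have index at least $6$. Hence $H_5^{S^1}(\Lambda,M)=0$, and $\delta$ is surjective for the pair $(\Lambda,M)$. It therefore suffices to show that $\delta$ vanishes for the pair $(\Lambda,\Lambda_1)$. Indeed, the map $H_5(\Lambda,M)\to H_5(\Lambda,\Lambda_1)$ is then zero.

The map $H_4^{S^1}(\Lambda_2,\Lambda_1)\to H_4^{S^1}(\Lambda,\Lambda_1)$ is an isomorphism, since all later indices are at least $6$. So we only need to consider the pair $(\Lambda_2,\Lambda_1)$. Let $F$ be the critical manifold of length $2/m$. The Thom isomorphism identifies $\delta$, up to sign, with the map
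$$
H_0^{S^1}(F)\longrightarrow H_1(F)
$$
which sends the generator to the class of the loop $t\mapsto\phi^{2t/m}v$, where $t\in[0,1]$ and $v\in F$. If $m=2$, then $F=Y$ is simply connected. If $m>2$, then $F=C\cong\R P^3$, and the loop runs twice around a Reeb orbit. In both cases its class is zero.
\end{proof}

\begin{lemma}\label{lem: even}
We have $H_5(\Lambda,M)\cong\Z$, and the image of $H_5(\Lambda_1,M)$ is contained in $2H_5(\Lambda,M)$.
\end{lemma}

\begin{proof}
The group structure of $S^3$ gives a homeomorphism $\Lambda\cong M\times\Omega M$. Under it, the first projection is the evaluation $\ev(\gamma)=\gamma(0)$, and the constant loops correspond to $M\times\{\mathrm{pt}\}$. The homology of $\Omega S^3$ is $\Z$ in each even degree and zero in odd degrees. So
$$
H_5(\Lambda,M)=H_3(M)\otimes H_2(\Omega M)\cong\Z .
$$
Its generator pairs non-trivially with $\beta=\tau\cup\ev^*\nu$, where $\tau$ generates $H^2(\Lambda,M;\Z_2)$ and $\nu$ generates $H^3(M;\Z_2)$.

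The group $H_5(\Lambda_1,M)$ is generated by the fundamental class of the negative disk bundle of $C$, which has rank two. The class $\tau$ pulls back to a multiple of the Thom class of this bundle, and the restriction of $\ev$ to the zero section is $\pi|_C$. Hence the value of $\beta$ on the fundamental class is a multiple of the mod two degree of $\pi|_C:C\to M$. But $C$ is $\iota$-invariant and $\pi\circ\iota=\pi$. So $\pi|_C$ factors through the double cover $C\to C/\iota$, and its degree is even.
\end{proof}

Lemmas \ref{lem: onto} and \ref{lem: even} contradict each other. Hence the metric is Zoll. \qed

\subsection{Quotients of even order}

\begin{proof}[Proof of Corollary \ref{cor: even}]
We pass to the universal cover, which is $S^3$ by the Poincar\'e conjecture. The lifted metric is Besse, and hence Zoll by Theorem \ref{thm: berger}. We normalize its prime length to be $1$. The deck group contains a free isometric involution $a$, which preserves the orientation by the Lefschetz fixed point theorem. Let $a_*$ be the induced map of $Y$. Then $a_*\phi^{1/2}$ is an involution which preserves $\alpha$ and commutes with $O(2)$. Let $F$ be its fixed point set. We claim that $F=Y$.

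A non-contractible closed geodesic of length $\ell$ in $N=S^3/a$ corresponds to a vector $v\in Y$ with $a_*v=\phi^\ell v$. Then $2\ell\in\Z$, and $\ell\notin\Z$ because $a$ is free. So $\ell\in\frac12+\Z$ and $v\in F$. The non-contractible loops in $N$ form a connected space, on which the energy is a Morse--Bott function. All indices are even, since $N$ is an orientable Besse three-manifold \cite{Wi01}. So there is exactly one critical manifold of index zero, and it must be preserved by the reversal of loops. It follows that $F$ has an $\iota$-invariant component $F_0$.

Suppose that $F_0\neq Y$. By Lemma \ref{lem: free}, $F_0$ is a circle bundle with even Euler number over a closed oriented surface, say of genus $g$. Then $\dim H_*(F_0;\Z_2)=4+4g$. The Smith inequality forces $g=0$ and $F=F_0$. Hence the fixed point set $F/S^1$ of the involution induced by $a$ on $B$ is a sphere, and the Lefschetz number of this involution is $2$.

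On the other hand, $a_*$ preserves $\alpha$ and the orientations of the fibers of $\pi$. By \eqref{eq: gysinB} the involution acts trivially on $H^*(B;\Q)$, so its Lefschetz number is $4$. This contradiction proves the claim.

Thus every geodesic starting at a point $x\in S^3$ reaches $a(x)$ at time $1/2$. A shortest non-contractible loop in $N$ is a closed geodesic, so it has length at least $1/2$. Hence the distance from $x$ to $a(x)$ is $1/2$, and every geodesic is minimizing up to time $1/2$. The lifted metric is therefore a wiedersehen metric. By the theorem of Berger, Kazdan, Weinstein and Yang \cite{Be78, Ya80}, every wiedersehen metric has constant curvature.
\end{proof}

\end{document}
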